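# Ultraproduct embeddings and the indecomposability of the II₁ factors of PSL(n, ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a subgroup of finite index in $PSL(n,\mathbb Z)$, $n\geq 11$. We prove that $L(\Gamma)$ is prime, and that in any crossed product decomposition $L(\Gamma)=B\rtimes\Lambda$ either $B$ is finite dimensional or $\Lambda$ is finite. We also prove that the II₁ factor of any free ergodic profinite action of $\Gamma$ has a unique group measure space Cartan subalgebra, so that all these actions are virtually W\*-superrigid. The proofs rest on a description of the embeddings of these factors into ultraproducts of matrix algebras.

## 0. Introduction

This paper takes up a theme of [P]: a separable II₁ factor can be studied through the positions it occupies inside ultraproduct factors. One of the examples in (1.7 of [P]) is the embedding of $L(PSL(n,\mathbb Z))$ into a matrix ultraproduct produced by a sequence of finite dimensional representations. We will see that for large $n$ every embedding is produced in this way, and that this leaves no room for decomposing the factor:

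**0.1. Theorem.** *Let $\Gamma$ be a subgroup of finite index in $PSL(n,\mathbb Z)$, $n\geq 11$.*

*1° $L(\Gamma)$ is prime, i.e., it is not a tensor product of two II₁ factors.*

*2° If $L(\Gamma)\simeq B\rtimes\Lambda$ for a trace preserving action of a group $\Lambda$ on a tracial von Neumann algebra $B$, then $B$ is finite dimensional or $\Lambda$ is finite. In particular, $L(\Gamma)$ is not a group measure space factor.*

Part 2° is an analogue of Margulis' normal subgroup theorem in which the decomposition need not be related to $\Gamma$ in any way.

The absence of Cartan subalgebras and primeness were first proved for the free group factors, in [V] and [G]. Deformation/rigidity methods later gave such results for hyperbolic groups and for lattices in products of rank one groups (see [OP], [PV2], [DHI]). These methods use weak amenability or bi-exactness, and $PSL(n,\mathbb Z)$ has neither property when $n\geq3$. For this group, subalgebras normalized by $\Gamma$ itself were classified in [KP], and weakly compact Cartan subalgebras were ruled out in [BIP]. Factors with no non-trivial crossed product decomposition were recently constructed in [FIT].

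A classification of the finite index bimodules between factors of property (T) lattices and arbitrary group factors has been announced in [OA]. We do not use it. It may give another route to 0.1.1°, but as far as we know it does not treat crossed products with a diffuse base, which are the subject of 0.1.2° and of our next result.

A probability measure preserving (pmp) action $\Gamma\curvearrowright X$ is *profinite* if $L^\infty(X)$ is generated by an increasing sequence of finite dimensional invariant subalgebras. An example is $SL(n,\mathbb Z)\curvearrowright SL(n,\mathbb Z_p)$, with $n$ odd.

**0.2. Theorem.** *Let $\Gamma$ be as in 0.1, let $\Gamma\curvearrowright X$ be an ergodic profinite action and denote $M=L^\infty(X)\rtimes\Gamma$.*

*1° $M$ is prime.*

*2° Assume the action is free. If $M=L^\infty(Y)\rtimes\Lambda$ for a free ergodic pmp action of an arbitrary countable group $\Lambda$, then $L^\infty(Y)$ is unitarily conjugate to $L^\infty(X)$, and the two actions are virtually conjugate.*

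In [BIP], the conclusion of 2° was obtained under the assumption that $\Lambda\curvearrowright Y$ is weakly compact (see 1.8). We show that this assumption is automatic. In fact, both theorems come from the following statement, in which $X$ may be a point.

**0.3. Theorem.** *Let $M=L^\infty(X)\rtimes\Gamma$ be as in 0.2. Let $\theta:M\to N_1\overline\otimes N_2$ be an embedding, with $N_1,N_2$ separable and embeddable into matrix ultraproducts. Let $\mathcal G$ be the group of unitaries $u\in M$ such that $\theta(u)=w\otimes q$ for some unitaries $w\in N_1$, $q\in N_2$. Assume there are $u_1,\dots,u_r\in\mathcal G$ whose second legs satisfy $\|\sum_s q_s\otimes\bar q_s\|<r$. Then $\mathcal G$ acts weakly compactly on $B=\theta^{-1}(N_1\otimes1)$.*

The proof uses the following lifting theorem. In the terminology of [BL], it says that $SL(n,\mathbb Z)$ is flexibly Hilbert–Schmidt stable. By [BL], the change of dimension cannot be avoided.

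**0.4. Theorem.** *Let $G=SL(n,\mathbb Z)$ or $PSL(n,\mathbb Z)$, $n\geq11$. Every homomorphism $G\to\mathcal U(\prod_\omega M_{d_k}(\mathbb C))$ is induced by a sequence of unitary representations of $G$ of dimensions $d_k'\geq d_k$, with $\lim_\omega d'_k/d_k=1$.*

To see how 0.4 bears on decompositions, suppose that $L(\Gamma)=B\rtimes\Lambda$. As in [PV1], the dual coaction embeds $L(\Gamma)$ into $L(\Gamma)\overline\otimes L(\Lambda)$. We replace the first leg by a matrix model of fixed size and keep the second leg infinite. The result is an almost representation of $\Gamma$ in which $B$ is nearly finite dimensional. By 0.4 it is close to a true representation. Character rigidity [Be] and the non-amenability of $\Lambda$ force most of this representation to be regular, so that it extends to $L(\Gamma)$. Inside a true copy of $L(\Gamma)$, the algebra $B$ is then close to a matrix algebra which $\Lambda$ almost normalizes. This is weak compactness.

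Thus, while [V] and [G] show that a decomposable factor has too few matrix models to be a free group factor, we show that it has too many to be $L(\Gamma)$. Stability and character rigidity have been related before, for other purposes, in [DV].

To prove 0.4, we extend each elementary matrix to a canonical one-parameter group indexed by the non-standard integers, and check the Steinberg relations. Bounded generation, used as in [BOT] and [BC], then produces a uniform almost representation of a finite group. The one-parameter groups come from the rigidity of centralizers of Kazhdan groups, discovered in [K], [KT], [AT] for permutations and in [ALT] for matrices.

Section 1 collects the known results we rely on. Section 2 constructs the one-parameter groups for permutations, and Section 3 transfers them to matrices and proves 0.4. Theorem 0.3 is proved in Section 4. Section 5 derives 0.1 and 0.2 and lists the questions we leave open.

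## 1. Preliminaries

**1.1. Conventions.** Von Neumann algebras carry a fixed faithful normal tracial state $\tau$. Embeddings are unital and trace preserving. We write $\bar M$ for the complex conjugate of $M$, and ucp for unital completely positive. Norms of tensors are minimal norms. By [H],
$$\Big\|\sum_s a_s\otimes\bar b_s\Big\|^2\leq\Big\|\sum_s a_s\otimes\bar a_s\Big\|\,\Big\|\sum_s b_s\otimes\bar b_s\Big\|.\tag{1.1.1}$$
By [C], a II₁ factor is amenable iff $\|\sum_{s=1}^r v_s\otimes\bar v_s\|=r$ for all finite families of unitaries $v_s$ in it.

If $\Gamma$ is an ICC Kazhdan group, then $L(\Gamma)$ has property (T) ([CJ]). Thus every $L(\Gamma)$-bimodule with almost central unit vectors has a non-zero central vector. Also, trace preserving ucp maps on $L(\Gamma)$ which converge pointwise to the identity in $\|\ \|_2$ do so uniformly on the unit ball.

**1.2. Ultraproducts and flows.** We fix a free ultrafilter $\omega$ on $\mathbb N$. Limits and the symbol $o(\cdot)$ refer to $\omega$, and assertions about the $k$-th coordinate are meant for $\omega$-almost all $k$. An asymptotic estimate that holds for every choice of a sequence $y_k\in Y_k$ holds uniformly over $Y_k$, as one sees by choosing a nearly worst $y_k$. We refer to this as *uniformity*.

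Let $\mathbf M=\prod_\omega M_{d_k}(\mathbb C)$. If $d_k'/d_k\to1$, corner inclusions identify $\mathbf M$ with $\prod_\omega M_{d_k'}(\mathbb C)$. A subalgebra of $\mathbf M$ is *internal* if it has the form $\prod_\omega A_k$. Its center is then $\prod_\omega\mathcal Z(A_k)$, which is internal as well.

For finite sets $X_k$, we denote by $\mathcal S=\mathcal S(X_k)$ the metric ultraproduct of the groups $\mathrm{Sym}(X_k)$, taken with the normalized Hamming distance $d$. It acts on $\mathbf A=\prod_\omega\ell^\infty(X_k)$. A subgroup of $\mathcal S$ is *ergodic* if it fixes only the scalars.

Let ${}^*\mathbb Z$ be the algebraic ultrapower of the ring $\mathbb Z$. A *flow* in $\mathcal S$, $\mathcal U(\mathbf A)$ or $\mathcal U(\mathbf M)$ is a homomorphism $x$ from ${}^*\mathbb Z$ to that group, of the form $x(t)=(x_k(t_k))_k$, where each $x_k$ is a periodic map on $\mathbb Z$. We say that $x$ is a flow *through* $x(1)$. By uniformity, the multiplicative defect of $x_k$ tends to $0$ uniformly on $\mathbb Z\times\mathbb Z$. Conjugates of flows are flows, and so are products of commuting flows.

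**1.3. Some Kazhdan groups.** Let $e_{ij}$ be the elementary matrices and put $[g,h]=ghg^{-1}h^{-1}$. For disjoint non-empty index sets $I,H,J$ with $|H|\geq3$, denote
$$\Sigma(I,H,J)=\langle e_{ih},\ e_{hh'},\ e_{hj}\ :\ i\in I,\ h\neq h'\in H,\ j\in J\rangle .$$
The $e_{ij}$ with $i\in I$, $j\in J$ belong to this group and are central in it. The quotient by them is a semidirect product of $SL(H,\mathbb Z)$ with copies of $\mathbb Z^H$ and of its dual, so it is Kazhdan. As $\Sigma(I,H,J)$ is perfect, it is Kazhdan too (1.7.11 in [BHV]). It is normalized by $SL(I,\mathbb Z)\times SL(J,\mathbb Z)$.

We also recall that $\mathbb F_2=\langle e_{12}^2,e_{21}^2\rangle$ is free and has finite index in $SL(2,\mathbb Z)$. Hence the pair $(\mathbb Z^2\rtimes\mathbb F_2,\mathbb Z^2)$ has the relative property (T).

**1.4. Commutants of Kazhdan groups.** The two main theorems of [ALT] give the following.

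**Theorem.** *Let $K$ be a Kazhdan group with finite generating set $S$, and let $\pi:K\to\mathcal U(\mathbf M)$ be a homomorphism.*

*(a) $\pi(K)'\cap\mathbf M$ is internal.*

*(b) There are $\kappa>0$, unitary lifts $u^+_{s,k},u^-_{s,k}$ of each $\pi(s)$, and partitions of $1\in M_{d_k}(\mathbb C)$ into projections commuting with these lifts, with the following property. On each block, with its normalized trace, $\sum_{s,\pm}\|[u^\pm_{s,k},x]\|_2^2\geq\kappa\|x-\tau(x)1\|_2^2$ for all $x$.*

Here $[\ ,\ ]$ is the additive commutator.

**1.5. Uniform almost homomorphisms.** Let $E$ be a countable amenable group. Let $f$ be a map from $E$ to $\mathrm{Sym}(d)$, resp. $U(d)$, whose multiplicative defect is at most $\delta$ on all of $E\times E$, in the Hamming distance, resp. in $\|\ \|_2$. Then $f$ is uniformly within $C\delta$ of a homomorphism into $\mathrm{Sym}(d')$, resp. of a corner of a homomorphism into $U(d')$. Here $d\leq d'\leq(1+C\delta)d$, and $C$ is an absolute constant. See (1.2 in [BC]), resp. [GH], [DOT].

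**1.6. Steinberg groups.** For a commutative ring $R$, the group $St_n(R)$ has generators $x_{ij}(t)$, $i\neq j$, $t\in R$. They are additive in $t$ and satisfy
$$[x_{ij}(t),x_{ab}(s)]=1\quad(a\neq j,\ b\neq i),\qquad [x_{ab}(s),x_{bj}(t)]=x_{aj}(st)\quad(a\neq j).$$
For $n\geq4$, the kernel of $St_n(R)\to SL(n,R)$ is central ([vdK]). For $n\geq5$, the group $St_n(\mathbb Z)$ is the universal central extension of $SL(n,\mathbb Z)$, and the kernel has order $2$ ([Mi]).

Since $\mathbb Z/N$ has stable rank one, row reduction writes each element of $SL(n,\mathbb Z/N)$ as a product of elementary matrices whose number is bounded in terms of $n$ alone.

**1.7. Character rigidity.** Let $G=PSL(n,\mathbb Z)$, $n\geq 3$. By [Be], an extremal character of $G$ either is $\delta_e$ or factors through a finite quotient. We use this in the following form.

Let $\pi$ be a homomorphism from $G$ to the unitary group of a tracial von Neumann algebra. For a normal subgroup $G_0$ of finite index, let $p_{G_0}\in\pi(G_0)''$ be the projection onto the $G_0$-fixed vectors. Put $z=1-\sup p_{G_0}$. Then $z$ commutes with $\pi(G)$, and $\tau(z\pi(g))=0$ for $g\neq e$. Thus $z\pi$ extends normally to $L(G)$.

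**1.8. Weak compactness.** A trace preserving action $\sigma:\Lambda\curvearrowright B$ is *weakly compact* (Sec. 3 in [OP]) if there is a net of normal states $\mu_j$ on $B\overline\otimes\bar B$, with both marginals equal to $\tau$, such that
$$\mu_j(v\otimes\bar v)\to1\quad(v\in\mathcal U(B)),\qquad\|\mu_j\circ(\sigma_g\otimes\bar\sigma_g)-\mu_j\|\to0\quad(g\in\Lambda).$$
This property passes to subgroups and to invariant subalgebras. Profinite actions are weakly compact. If a free ergodic action $\Lambda\curvearrowright Y$ is weakly compact, then so is the action of the whole normalizer of $L^\infty(Y)$ in $L^\infty(Y)\rtimes\Lambda$ ([OP]). The Cartan subalgebra is then called weakly compact.

Let $\Gamma$ be a lattice in $PSL(n,\mathbb R)$, $n\geq3$, and let $\Gamma\curvearrowright X$ be a free ergodic pmp action. We need two more results.

(1.8.1) Up to unitary conjugacy, $L^\infty(X)\rtimes\Gamma$ has at most one weakly compact Cartan subalgebra ([BIP]).

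(1.8.2) If the action is profinite, then any free ergodic action orbit equivalent to it is *virtually conjugate* to it. This means that suitable finite index subgroups have conjugate actions on some of their ergodic components ([I]).

## 2. Flows of permutations

In 2.1–2.4, $K$ is a Kazhdan group with finite generating set $S$, and $\mathbb F$ is the free group on $S$. For a subset $T$ of an $\mathbb F$-set we put $b(T)=\sum_{s\in S}|sT\triangle T|$. The first three lemmas are versions of results in [K], [KT], [AT]. We prove them because our actions need not be free.

**2.1. Lemma.** *There is $c>0$ with the following property. Let $T_k$ be non-empty subsets of finite $\mathbb F$-sets, such that $b(T_k)\leq c|T_k|$ and $|wT_k\triangle T_k|=o(|T_k|)$ for each $w\in\ker(\mathbb F\to K)$. Then there are subsets $U_k$ with $|U_k\triangle T_k|\leq|T_k|/10$ and $b(U_k)=o(|T_k|)$.*

*Proof.* Give the $k$-th $\mathbb F$-set the counting measure divided by $|T_k|$, and form the ultraproduct of the real $L^2$-spaces. The vector $\xi=(1_{T_k})_k$ is fixed by the kernel, so it lies in a representation of $K$. Also $\sum_s\|s\xi-\xi\|^2\leq c$. For $c$ small enough, property (T) gives an invariant vector $\eta=(\eta_k)_k$ with $\|\xi-\eta\|^2<1/90$.

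For $1/3\leq\lambda\leq2/3$, the set $U_\lambda=\{\eta_k>\lambda\}$ satisfies
$$|U_\lambda\triangle T_k|\leq9\sum_x|\eta_k(x)-1_{T_k}(x)|^2\leq|T_k|/10 .$$
With $V=U_{1/3}$, the Cauchy–Schwarz inequality gives
$$\int_{1/3}^{2/3}|sU_\lambda\triangle U_\lambda|\,d\lambda\leq\sum_{x\in V\cup sV}|\eta_k(x)-\eta_k(s^{-1}x)|=o(|T_k|).$$
So a suitable $U_\lambda$ will do. ∎

From now on we fix a homomorphism $K\to\mathcal S(X_k)$.

**2.2. Lemma.** *There are partitions $\mathcal Y_k$ of $X_k$ and lifts $s_k$ of the generators which preserve each piece, such that for every choice of $Y_k\in\mathcal Y_k$ the restrictions define an ergodic homomorphism $K\to\mathcal S(Y_k)$. Moreover, $\mathbf A^K=\prod_\omega\ell^\infty(\mathcal Y_k)$.*

*Proof.* Start with arbitrary lifts. By a diagonal argument, there are $X_k^0\subset X_k$ of density tending to $1$, such that each $w\in\ker(\mathbb F\to K)$ fixes $X_k^0$ pointwise for almost all $k$. By 2.1 and uniformity, there is $\alpha_k\to0$ such that each non-empty $T\subset X_k^0$ with $b(T)\leq c|T|$ admits a set $U$ with $|U\triangle T|\leq|T|/10$ and $b(U)\leq\alpha_k|T|$.

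Fix $k$. As long as possible, choose a non-empty $T_i\subset X_k^0\setminus\bigcup_{l<i}U_l$ with $b(T_i)\leq c|T_i|$, of least cardinality. Let $U_i$ be the corresponding set and put $Y_i=U_i\setminus\bigcup_{l<i}U_l$. Then $0.9|T_i|\leq|Y_i|\leq1.1|T_i|$. An edge $(x,s_kx)$ that enters or leaves some $Y_i$ crosses the boundary of some $U_l$. So there are at most $\sum_l b(U_l)=o(|X_k|)$ such edges.

The set $T=X_k^0\setminus\bigcup_iY_i$ therefore has $b(T)=o(|X_k|)$. As the process has stopped, $b(T)\geq c|T|$, and so $|T|=o(|X_k|)$. By the minimality of $T_i$,
$$b(T')\geq c|T'|\quad\text{whenever }T'\subset Y_i\cap X_k^0,\ |T'|\leq|Y_i|/2.\tag{1}$$

For a suitable $\beta_k\to0$, the sets $Y_i$ with $b(Y_i)+|Y_i\setminus X_k^0|\leq\beta_k|Y_i|$ cover all but $o(|X_k|)$ points. Keep these as pieces, and split the rest of $X_k$ into singletons. Redefine $s_k$ at the points it sends out of their piece, so that it preserves all pieces. On any sequence of pieces the relations of $K$ hold asymptotically, and (1) gives ergodicity.

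Finally, an asymptotically invariant set is asymptotically invariant inside most pieces. By ergodicity and uniformity it is close to a union of pieces. ∎

Denote by $C(K)$ the centralizer of the image of $K$ in $\mathcal S$, and by $C_0(K)$ its subgroup of elements acting trivially on $\mathbf A^K$.

**2.3. Lemma.** *There are finite groups $G_Y$, $Y\in\mathcal Y_k$, and maps $G_Y\to\mathrm{Sym}(Y)$, which induce an isomorphism from the metric ultraproduct of the groups $G_k=\prod_{Y\in\mathcal Y_k}G_Y$ onto $C_0(K)$. Here $G_k$ has the metric $d(a,a')=\sum\{|Y|:a_Y\neq a'_Y\}/|X_k|$.*

*Proof.* For $u\in\mathrm{Sym}(Y)$ put $\mathrm{def}(u)=\sum_sd(s_kus_k^{-1},u)$, computed on $Y$. Fix a sequence of pieces $Y_k$, and let $C$ be the centralizer of $K$ in $\mathcal S(Y_k)$. The set where two elements of $C$ agree is invariant. So distinct elements of $C$ are at distance $1$.

We claim that if $\mathrm{def}(u_k)\leq c/2$, then $(u_k)_k$ is within $1/5$ of $C$. Apply 2.1 to the graph $T_k$ of $u_k$, for the diagonal action on $Y_k\times Y_k$. Let $U_k'$ consist of the points of $U_k$ which are alone in $U_k$ in both their row and their column. Each point of $U_k\triangle T_k$ excludes at most two points of $T_k$ from $U'_k$, so $|U_k'\cap T_k|\geq\frac45|Y_k|$. For the same reason, $b(U_k')=o(|Y_k|)$. By ergodicity, the domain of the partial bijection $U'_k$ has density tending to $1$. It thus defines an element of $C$, which proves the claim.

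By uniformity there is $\delta_k\to0$ such that, on every piece $Y$, each $u$ with $\mathrm{def}(u)\leq c/2$ is within $1/4$ of the set $P_Y=\{v:\mathrm{def}(v)\leq\delta_k\}$. For every sequence of pieces, the ultraproduct of the sets $P_{Y_k}$ is then equal to $C$.

By uniformity again, there is $\varepsilon_k\to0$ such that, on every piece:

- any two elements of $P_Y$ are at distance $\leq\varepsilon_k$ or $\geq1-\varepsilon_k$;
- products and inverses of elements of $P_Y$ are within $\varepsilon_k$ of $P_Y$.

Once $\varepsilon_k<1/10$, the classes of close elements of $P_Y$ form a finite group $G_Y$. Choosing representatives, we get an isometric homomorphism $\prod_\omega G_k\to C_0(K)$.

To see that it is onto, let $u\in C_0(K)$. It preserves asymptotically every union of pieces. Taking a random union shows that $u$ has a lift preserving all pieces. On pieces of total density tending to $1$, this lift has defect $o(1)$, and is therefore within $o(1)$ of $P_Y$. ∎

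**2.4. Proposition.** *Let $a$ be the image of a central element of $K$. There is a unique flow $\phi$ through $a$ which commutes with $K$. Its values act trivially on $\mathbf A^K$ and commute with $C(K)$.*

*Proof.* We first note that two commuting flows through the same element are equal. Indeed, their quotient is a flow through $1$. By 1.5 it is uniformly close to homomorphisms $t\mapsto h_k^t$ on slightly larger sets. The support of $h_k$ has density tending to $0$, and it contains the support of every power of $h_k$.

Now $a\in C_0(K)$. Represent it by $a_k\in G_k$, as in 2.3, and put $\phi(t)=(a_k^{t_k})_k$. This is a flow in $C_0(K)$. Since $d(ga_k^tg^{-1},a_k^t)\leq d(ga_kg^{-1},a_k)$ for $g\in G_k$, it commutes with every element of $C_0(K)$ that commutes with $a$. In particular it commutes with any other flow through $a$ in $C_0(K)$, and so it is the only such flow.

The group $C(K)$ normalizes $C_0(K)$ and commutes with $a$. Hence it commutes with $\phi$. Any flow through $a$ with values in $C(K)$ therefore commutes with $\phi$, and is equal to it. ∎

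Suppose $SL(m,\mathbb Z)$ acts on a von Neumann algebra. We call a tuple $z_1,\dots,z_m$ of commuting unitaries a *column* if
$$e_{ab}(z_b)=z_az_b,\qquad e_{ab}(z_l)=z_l\quad(l\neq b).$$
A *column of flows* is a tuple $x_1,\dots,x_m$ of mutually commuting flows such that $x_1(t),\dots,x_m(t)$ is a column for every $t$.

**2.5. Proposition.** *Let $m\geq6$, let $L=SL(m,\mathbb Z)\to\mathcal S$ be a homomorphism, and let $z_1,\dots,z_m\in\mathbf A$ be a column. Then there is a column of flows $x_i$ in $\mathcal U(\mathbf A)$ with $x_i(1)=z_i$. It is fixed by every element of $\mathcal S$ which commutes with $L$ and fixes the $z_i$.*

*Proof.* Let $\phi_{ij}$ be the flow through $e_{ij}$ given by 2.4 for the group $\Sigma(\{i\},\{i,j\}^c,\{j\})$. This group contains every $e_{ab}$ with $a\neq j$, $b\neq i$. By uniqueness, $\phi_{ij}$ is also the flow attached to any $\Sigma(I,H,J)$ with $i\in I$, $j\in J$.

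Let $L_l=\langle e_{ab}:b\neq l\rangle$. If $l\neq j$, then $L_l$ contains $\Sigma(\{i\},H,\{j\})$ for a triple $H$ avoiding $i,j,l$. Thus
$$\phi_{ij}(t)\text{ fixes }\mathbf A^{L_l}\text{ pointwise, for }l\neq j.\tag{1}$$
In particular it fixes $z_l$. Next, for distinct $i,j,l$ we have
$$e_{li}\phi_{ij}(t)e_{li}^{-1}=\phi_{lj}(t)\phi_{ij}(t),\qquad e_{jl}\phi_{ij}(t)e_{jl}^{-1}=\phi_{ij}(t)\phi_{il}(-t).\tag{2}$$
Indeed, the two sides of the first identity are flows through $e_{lj}e_{ij}$ which commute with $\Sigma(\{i,l\},H,\{j\})$, so 2.4 applies. For the second identity, use $\Sigma(\{i\},H,\{j,l\})$.

For $j\neq i$, define $x_i(t)=\phi_{ij}(t)(z_j)\,z_j^*$. Then $x_i(1)=z_i$. We check that $x_i(t)$ is fixed by each $e_{ab}$ with $b\neq i$:

- If $a,b\neq j$, then $e_{ab}$ commutes with $\phi_{ij}$ and fixes $z_j$.
- If $b=j$, then $e_{aj}$ commutes with $\phi_{ij}$ and multiplies $z_j$ by $z_a$, which $\phi_{ij}$ fixes.
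- If $a=j$, then $e_{jb}$ fixes $z_j$, and we use the second identity in (2) together with $\phi_{ib}(-t)(z_j)=z_j$.

So $x_i(t)\in\mathbf A^{L_i}$. For $l\neq i,j$, the group $L_i$ contains a signed permutation matrix taking $z_j$ to $z_l$ and $e_{ij}$ to $e_{il}$, hence $\phi_{ij}$ to $\phi_{il}$. Thus $x_i(t)$ does not depend on $j$. By (1),
$$x_i(s+t)=\phi_{ij}(s)\big(x_i(t)z_j\big)z_j^*=x_i(t)x_i(s),$$
so $x_i$ is a flow. Taking $j\neq i,l$, we get from (1) and (2)
$$e_{li}(x_i(t))=\phi_{lj}(t)\big(x_i(t)z_j\big)z_j^*=x_i(t)x_l(t).$$
So the $x_i$ form a column of flows. The last assertion holds because $\phi_{ij}$ commutes with the centralizer of $L$. ∎

## 3. Lifting representations of SL(n, ℤ)

In this section, a homomorphism into $\mathcal U(\mathbf M)$ acts on $\mathbf M$ by conjugation.

**3.1. Lemma.** *Let $m\geq6$, and let $\pi:SL(m,\mathbb Z)\to\mathcal U(\mathbf M)$ normalize an internal abelian subalgebra $\mathbf Z=\prod_\omega Z_k$. Then every column in $\mathbf Z$ is the value at $1$ of a column of flows in $\mathbf Z$.*

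*Proof.* We reduce to 2.5. Let $p_y$, $y\in Y_k$, be the minimal projections of $Z_k$, and let $w(y)$ be their ranks. For a generator $s$, let $u_k$ be a unitary lift of $\pi(s)$ and put $P(y,y')=\tau(u_kp_yu_k^*p_{y'})$. This is a probability measure on $Y_k\times Y_k$ with marginals $\tau(p_y)$.

If $z=\sum_y\pm p_y$ has independent random signs, then
$$\mathbb E\,\|u_kzu_k^*-E_{Z_k}(u_kzu_k^*)\|_2^2=\sum_{y,y'}P(y,y')\Big(1-\frac{P(y,y')}{\tau(p_{y'})}\Big).$$
This tends to $0$ by uniformity, and the same applies to $u_k^*$. So for some $\varepsilon_k\to0$, the pairs with
$$P(y,y')\geq(1-\varepsilon_k)\max(\tau(p_y),\tau(p_{y'}))$$
have total mass tending to $1$. They form the graph of a partial injection $s_k$ of $Y_k$, which induces $\mathrm{Ad}\,\pi(s)$ on $\mathbf Z$. It changes $\log w$ by $O(\varepsilon_k)$.

For $\vartheta\in[0,1]$, round $w(y)$ down to the progression $\exp((\vartheta+\mathbb Z)\sqrt{\varepsilon_k})$, and then up to an integer $r(y)$. Then $r/w\to1$ uniformly. Averaging over $\vartheta$ shows that, for some $\vartheta$, we have $r(s_ky)=r(y)$ for all generators outside a set of mass $O(\sqrt{\varepsilon_k})$.

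Put $X_k=\{(y,i):y\in Y_k,\ i\in\mathbb Z/r(y)\}$, so that $\mathbf Z$ embeds in $\mathbf A$. Extend the partial maps $(y,i)\mapsto(s_ky,i)$, defined where $r(s_ky)=r(y)$, to permutations of $X_k$. A relator acts trivially on $\mathbf Z$. Testing it on random signs shows that it fixes most $y$, hence most $(y,i)$. We thus get a homomorphism $SL(m,\mathbb Z)\to\mathcal S(X_k)$ which extends the action on $\mathbf Z$.

The translations $(y,i)\mapsto(y,i+t_k)$, $t\in{}^*\mathbb Z$, commute with this homomorphism, and their common fixed point algebra is $\mathbf Z$. So the flows given by 2.5 take values in $\mathbf Z$. Applying the expectation onto $Z_k$ to their lifts, and taking unitary parts, exhibits them as flows in $\mathcal U(\mathbf M)$. ∎

**3.2. Lemma.** *Let $m\geq2$ and let $\pi:SL(m,\mathbb Z)\to\mathcal U(\mathbf M)$ be a homomorphism. Two columns of flows which commute with each other and agree at $t=1$ are equal.*

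*Proof.* Taking quotients and considering two indices at a time, we may assume that $m=2$ and $x_1(1)=x_2(1)=1$. We have to show that $x_1$ and $x_2$ are trivial.

Let $N_k$ be a common period of their lifts, and put $V_k=(\mathbb Z/N_k)^2$. Let $\mathcal H_k$ be the $L^2$-space of functions $V_k\to L^2(M_{d_k}(\mathbb C))$, for the uniform probability measure. Let $\mathbb Z^2$ act on it by translations. Let each free generator $A$ of the group $\mathbb F_2$ in 1.3 act by
$$(A\eta)(v)=u_k\,\eta(A^{-1}v)\,u_k^*,$$
where $u_k$ is a unitary lift of $\pi(A)$. This is a true representation of $\mathbb Z^2\rtimes\mathbb F_2$.

The unit vectors $\xi_k(v)=x_{1,k}(v_1)x_{2,k}(v_2)$ are asymptotically invariant under $\mathbb F_2$, by the column relations. They are asymptotically invariant under the generators of $\mathbb Z^2$, because $x_i(1)=1$. By the relative property (T), $\xi_k$ is within $o(1)$ of a constant function. On the other hand, translating $\xi_k$ by $t_k$ in the $i$-th coordinate multiplies it by $x_{i,k}(t_k)$, up to $o(1)$. Thus $x_i(t)=1$ for all $t$. ∎

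**3.3. Proposition.** *Let $n\geq11$ and let $\pi:SL(n,\mathbb Z)\to\mathcal U(\mathbf M)$ be a homomorphism. There are flows $x_{ij}$ through $\pi(e_{ij})$ which satisfy the Steinberg relations over ${}^*\mathbb Z$.*

*Proof.* We omit $\pi$ from the notation. For a subgroup $\Sigma$, we write $\Sigma'$ for its commutant in $\mathbf M$, and $\Sigma''$ for the commutant of $\Sigma'$ in $\mathbf M$.

*Construction.* Fix $j$. Call $(I,H)$ admissible if $I,H,\{j\}$ are disjoint, $|I|\geq6$ and $|H|\geq3$. For $\Sigma=\Sigma(I,H,\{j\})$, the abelian algebra $\Sigma'\cap\Sigma''$ is internal by 1.4(a). It is normalized by $SL(I,\mathbb Z)$ and contains the column $(e_{ij})_{i\in I}$. By 3.1, this column extends to a column of flows in $\Sigma'\cap\Sigma''$.

Suppose $I\subset I_1$ and $H\subset H_1$, and let $\Sigma_1$ be the group attached to $(I_1,H_1)$. The flows for $(I,H)$ lie in $\Sigma_1''$, and those for $(I_1,H_1)$ lie in $\Sigma_1'$. So they commute, and by 3.2 they agree for $i\in I$.

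Any two admissible pairs with $i\in I$ are joined by a chain of such inclusions, keeping $i\in I$ throughout. Indeed, a pair with $|I|=6$, $|H|=3$ leaves an unused index, which can be exchanged with any element of $H$ or of $I\setminus\{i\}$. We therefore obtain flows $x_{ij}$ which do not depend on $(I,H)$, and
$$x_{ij}(t)\in\Sigma(I,H,\{j\})''\quad\text{for all admissible }(I,H)\text{ with }i\in I.\tag{1}$$
Choosing $I$ to contain the indices involved other than $j$, we also get
$$[e_{ab},x_{ij}(t)]=1\quad(a\neq j,\ b\neq i),\qquad[e_{ai},x_{ij}(t)]=x_{aj}(t)\quad(a\neq j).\tag{2}$$

*The commutation relations.* Let $a\neq j$ and $b\neq i$. Choose a triple $H$ avoiding $i,j,a,b$, and a six element set $I\ni i$ avoiding $H,j,b$. By (2), $x_{ab}(s)$ commutes with $\Sigma(I,H,\{j\})$. So (1) gives
$$[x_{ij}(t),x_{ab}(s)]=1.\tag{3}$$

*The commutator relations.* Let $a,b,j$ be distinct. Fix $t$ and put $y=x_{bj}(t)$. Choose disjoint sets $I\ni a$ and $H$, of sizes $6$ and $3$, avoiding $b$ and $j$. For $i\in I$ put
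$$v_i(s)=y^{-1}x_{ib}(s)y,\qquad v_i'(s)=x_{ij}(st)x_{ib}(s).$$
By (2) and (3), these are two columns of flows for $SL(I,\mathbb Z)$, and they agree at $s=1$. We show that they commute with each other.

By (3), $v_i(s)$ commutes with the flows $x_{i'j}$, $i'\in I$. By (1), it remains to check that it commutes with $\Sigma=\Sigma(I,H,\{b\})$, i.e., that $x_{ib}(s)$ commutes with $y\Sigma y^{-1}$. By (2), $y$ commutes with the generators $e_{i'h}$ and $e_{hh'}$ of $\Sigma$, while $ye_{hb}y^{-1}=x_{hj}(-t)e_{hb}$. All these elements commute with $x_{ib}(s)$, by (3).

So 3.2 gives $v_a=v_a'$. In view of (3), this says that $[x_{ab}(s),x_{bj}(t)]=x_{aj}(st)$. ∎

*Proof of 0.4.* Let first $\pi:SL(n,\mathbb Z)\to\mathcal U(\mathbf M)$ have trivial relative commutant. Let $N_k$ be a common period for the lifts of the flows in 3.3, and let $R$ be the algebraic ultraproduct of the rings $\mathbb Z/N_k$. The flows define a homomorphism $St_n(R)\to\mathcal U(\mathbf M)$. By 1.6, the image of the kernel of $St_n(R)\to SL(n,R)$ commutes with $\pi$, so it consists of scalars.

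Write each $g\in G_k=SL(n,\mathbb Z/N_k)$ as a product of boundedly many elementary matrices. Let $\rho_k(g)$ be the corresponding product of the lifts of the flows. By the above and uniformity, there are $c_k(g,h)\in\mathbb T$ with
$$\sup_{g,h\in G_k}\|\rho_k(g)\rho_k(h)-c_k(g,h)\rho_k(gh)\|_2\to0 .$$
Moreover, for $g\in SL(n,\mathbb Z)$, the element $(\rho_k(g\bmod N_k))_k$ is a scalar multiple of $\pi(g)$.

By associativity, the coboundary of $c_k$ is uniformly close to $1$. Its small logarithm is a real 3-cocycle on the finite group $G_k$. By averaging, this is the coboundary of a uniformly small 2-cochain. After a uniformly small change we may therefore assume that $c_k$ is a 2-cocycle.

Let $E_k$ be the corresponding central extension of $G_k$ by the subgroup of $\mathbb T$ generated by the values of $c_k$. It is countable and amenable, and $(\lambda,g)\mapsto\lambda\rho_k(g)$ has uniformly small defect on it. By 1.5, this map is uniformly close to a representation of $E_k$ of dimension $(1+o(1))d_k$.

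By 1.6, the map $St_n(\mathbb Z)\to G_k$ lifts to $E_k$, so we obtain representations $\pi_k$ of $St_n(\mathbb Z)$. They induce $\pi$ up to a character. As $St_n(\mathbb Z)$ is perfect, they induce $\pi$. The kernel of $St_n(\mathbb Z)\to SL(n,\mathbb Z)$ acts by a central involution which tends to $1$ in $\|\ \|_2$. Replacing $\pi_k$ by the trivial representation on its $(-1)$-eigenspace settles this case.

For a general $\pi$, apply 1.4(b) to a finite presentation of $SL(n,\mathbb Z)$. There is $\beta_k\to0$ such that, outside blocks of total trace $o(1)$, both the defining relations for the $u^+_{s,k}$ and the equalities $u_{s,k}^+=u^-_{s,k}$ hold up to $\beta_k$ in the normalized norm of the block. Any sequence of the remaining blocks carries a homomorphism with trivial relative commutant. By the first case and uniformity, on each remaining block the $u^+_{s,k}$ are within $o(1)$ of a representation whose dimension is larger by a factor $1+o(1)$. We take the direct sum of these representations, with the trivial one on the discarded blocks.

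Finally, for $PSL(n,\mathbb Z)$ with $n$ even, we discard in the same way the $(-1)$-eigenspace of $\pi_k(-1)$. ∎

## 4. Normal lifts and weak compactness

**4.1. Notation.** We keep the assumptions of 0.3. If $\Gamma$ has index $l$ in $PSL(n,\mathbb Z)$, then the induced action is ergodic and profinite, with crossed product $M_l(\mathbb C)\otimes M$. Replacing $\theta$ by $\mathrm{id}\otimes\theta$ and $N_1$ by $M_l(\mathbb C)\otimes N_1$, we may and will assume that $\Gamma=PSL(n,\mathbb Z)$.

Let $A_i\subset L^\infty(X)$ be an increasing generating sequence of finite dimensional invariant subalgebras. Let $\Gamma_i$ be the kernel of the action on $A_i$. Let $\mathcal C$ be the full crossed product by $\Gamma$ of the norm closure of $\bigcup_iA_i$. It maps onto a weakly dense C\*-subalgebra of $M$.

Fix embeddings $N_1\subset\prod_\omega M_{d_j}(\mathbb C)$, with $d_j\to\infty$, and $N_2\subset\mathbf N=\prod_\omega M_{f_k}(\mathbb C)$. Put $\mathbf N_j=M_{d_j}(\mathbb C)\otimes\mathbf N$. Then $N_1\overline\otimes N_2\subset\prod_\omega\mathbf N_j$, and we view $\theta$ as taking values in this ultraproduct. Changing $d_j$ by $o(d_j)$ does not affect this picture.

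**4.2. Lemma.** *After such a change, there are homomorphisms $\pi_j:\Gamma\to\mathcal U(\mathbf N_j)$, integers $i(j)\to\infty$, and ucp maps $\psi_j:A_{i(j)}\to\mathbf N_j$ which are equivariant for $\mathrm{Ad}\,\pi_j$, such that*
$$\Psi_j(au_g)=\psi_j(E_{A_{i(j)}}(a))\,\pi_j(g)$$
*defines ucp maps $\mathcal C\to\mathbf N_j$ that induce $\theta$ on $\mathcal C$.*

*Proof.* Fix a finite presentation of $\Gamma$. By 0.4 and the usual argument by contradiction, for each $\varepsilon>0$ there is $\delta>0$ with the following property. Unitary matrices that satisfy the relations up to $\delta$ are $\varepsilon$-close to a representation whose dimension is larger by a factor at most $1+\varepsilon$.

Lift the generators to unitaries in $\mathbf N_j=\prod_{k\to\omega}M_{d_jf_k}(\mathbb C)$. The relations hold up to an error that tends to $0$ with $j$. So for some $\varepsilon_j\to0$, and for almost all $k$, the $k$-th coordinates are $\varepsilon_j$-close to a representation of dimension at most $(1+\varepsilon_j)d_jf_k$. We replace $d_j$ by $\lceil(1+\varepsilon_j)d_j\rceil$ and add trivial summands. This gives homomorphisms $\pi_j$ which induce $\theta_{|\Gamma}$.

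For fixed $i$, lift the restriction of $\theta$ to $A_i$ to unital $*$-homomorphisms $\psi^0_j:A_i\to\mathbf N_j$. The group $\Gamma$ acts unitarily on the Hilbert space of linear maps $A_i\to L^2\mathbf N_j$, by
$$(g\psi)(a)=\pi_j(g)\,\psi(g^{-1}a)\,\pi_j(g)^*.$$
The vectors $\psi_j^0$ are asymptotically invariant. The projection of $\psi_j^0$ onto the invariant vectors lies in the closed convex hull of its orbit, so it is an equivariant ucp map. By property (T), it is within $o(1)$ of $\psi_j^0$. Letting $i=i(j)$ tend to infinity slowly enough, we get the maps $\psi_j$.

If $x_s=a_su_{g_s}$, then equivariance gives
$$\Psi_j(x_s^*x_{s'})=\pi_j(g_s)^*\,\psi_j(E_{A_{i(j)}}(a_s^*a_{s'}))\,\pi_j(g_{s'}),$$
which is a positive matrix. So $\Psi_j$ extends to a ucp map on $\mathcal C$. ∎

**4.3. Proposition.** *There are normal trace preserving ucp maps $\Phi_j:M\to\mathbf N_j$ such that $\theta(x)=(\Phi_j(x))_j$ for all $x\in M$.*

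*Proof.* Let $z_j$ be the projection attached to $\pi_j$ in 1.7. Then $1-z_j$ is the increasing limit of the projections $p=p_{G_0}$, where $G_0\subset\Gamma_{i(j)}$ is normal of finite index in $\Gamma$. Each such $p$ commutes with the range of $\Psi_j$, and hence so does $z_j$.

*The finite dimensional part is negligible.* We show that $\tau(1-z_j)\to0$. Let $u_1,\dots,u_r$ be the unitaries in the statement of 0.3, with $\theta(u_s)=w_s\otimes q_s$. Define $\kappa<1$ by $\|\sum_sq_s\otimes\bar q_s\|=\kappa^2r$. Put $y_{s,j}=w_{s,j}\otimes q_s\in\mathbf N_j$, where the $w_{s,j}$ are unitary lifts of $w_s$.

Given $\varepsilon>0$, Kaplansky's theorem provides contractions $c_s\in\mathcal C$ whose images in $M$ are within $\varepsilon$ of $u_s$ in $\|\ \|_2$. Then
$$\lim_j\|\Psi_j(c_s)-y_{s,j}\|_2\leq\varepsilon.\tag{1}$$

For $p=p_{G_0}$ as above, we have $p\Psi_j=\Psi'\circ\beta$. Here $\beta$ is the natural ucp map from $\mathcal C$ onto the finite dimensional C\*-algebra $F=A_{i(j)}\rtimes(\Gamma/G_0)$, and $\Psi':F\to\mathbf N_j$ is completely positive with $\Psi'(1)=p$. The functional $y\otimes\bar f\mapsto\tau(y\Psi'(f)^*)$ is positive on $\mathbf N_j\otimes\bar F$. This algebra has only one C\*-norm, so the functional has norm $\tau(p)$. Using (1.1.1), we get
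$$\Big|\sum_s\tau\big(y_{s,j}\,p\,\Psi_j(c_s)^*\big)\Big|\leq\tau(p)\Big\|\sum_sw_{s,j}\otimes q_s\otimes\overline{\beta(c_s)}\Big\|\leq\kappa r\,\tau(p).$$
Passing to the limit, the same bound holds with $1-z_j$ in place of $p$. By (1), the left side is then at least $r(\tau(1-z_j)-\varepsilon-o(1))$. Hence $(1-\kappa)\lim_j\tau(1-z_j)\leq\varepsilon$. As $\varepsilon$ is arbitrary, the limit is $0$.

*The regular part is normal.* By 1.7, $z_j\pi_j$ extends normally to $L(\Gamma)$. For $a\in A_{i(j)}$, the functional $x\mapsto\tau(\psi_j(a)z_j\pi_j(x))$ on $L(\Gamma)$ is thus normal, and it is invariant under conjugation by $\Gamma_{i(j)}$. Its values on the $u_g$ tend to $0$ at infinity, and each $g\neq e$ has infinitely many conjugates under $\Gamma_{i(j)}$. So it vanishes on $u_g$ for $g\neq e$. Also, by ergodicity, $\tau(z_j\psi_j(a))=\tau(z_j)\tau(a)$.

It follows that
$$\Phi_j=z_j\Psi_j+\tau(\cdot)(1-z_j)$$
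is a trace preserving ucp map on $\mathcal C$. Such a map is contractive for $\|\ \|_2$, so it extends to a normal trace preserving ucp map on $M$. Since $\tau(z_j)\to1$, the $\Phi_j$ induce $\theta$ on $\mathcal C$, and by $\|\ \|_2$-density on all of $M$. ∎

*Proof of 0.3.* Let $E_j=\mathrm{id}\otimes\tau:\mathbf N_j\to M_{d_j}(\mathbb C)$. Since the range of $E_j$ is finite dimensional, the formula
$$\nu_j(x\otimes\bar y)=\tau(E_j(x)E_j(y)^*)$$
defines a normal state on $\mathbf N_j\overline\otimes\bar{\mathbf N}_j$. By 4.3, $\mu_j=\nu_j\circ(\Phi_j\otimes\bar\Phi_j)$ is a normal state on $M\overline\otimes\bar M$, with both marginals equal to $\tau$. If $v\in\mathcal U(B)$, then $\theta(v)\in N_1\otimes1$, and so
$$\mu_j(v\otimes\bar v)=\|E_j\Phi_j(v)\|_2^2\to1.$$

Now let $u\in\mathcal G$, with $\theta(u)=w\otimes q$. Note that $u$ normalizes $B$. Let $w_j$ be unitary lifts of $w$, and put
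$$y_j=w_j\otimes q,\qquad W=y_j\otimes\bar y_j,\qquad U=u\otimes\bar u.$$
The state $\nu_j$ is invariant under $\mathrm{Ad}\,W$. Realize $\nu_j$ by a unit vector $\Omega$, and let $\Phi_j\otimes\bar\Phi_j=V^*\rho(\cdot)V$ be a Stinespring dilation in that representation. Then
$$\|\rho(U)V\Omega-VW\Omega\|^2=2-2\,\|E_j(y_j^*\Phi_j(u))\|_2^2\to0 .$$
The vector $\rho(U)V\Omega$ implements the state $x\mapsto\mu_j(U^*xU)$, while $VW\Omega$ implements $\mu_j$. Hence $\|\mu_j\circ\mathrm{Ad}\,U^*-\mu_j\|\to0$. The restrictions of the $\mu_j$ to $B\overline\otimes\bar B$ thus satisfy the conditions in 1.8. ∎

## 5. Indecomposability and uniqueness of decompositions

Let $M=L^\infty(X)\rtimes\Gamma$ be as in 0.2, where $X$ may be a point. We begin with two observations.

First, $M$ is embeddable into a matrix ultraproduct. Indeed, it is generated by the increasing sequence of algebras $A_i\rtimes\Gamma$, and each of these is a matrix algebra over the factor of a residually finite group.

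Second, $L(\Gamma)'\cap M=\mathbb C$, since $\Gamma$ is ICC and acts ergodically. So $M$ is a II₁ factor and, by property (T), it has no non-trivial central sequences.

**5.1. Corollary.** *If $M=B\rtimes\Lambda$ with $\Lambda$ non-amenable, then $\Lambda\curvearrowright B$ is weakly compact.*

*Proof.* Let $v_g$, $g\in\Lambda$, be the canonical unitaries. Apply 0.3 to the embedding
$$\theta:M\to M\overline\otimes L(\Lambda),\qquad\theta(bv_g)=bv_g\otimes\lambda_g.$$
Both legs are embeddable, because $L(\Lambda)\subset M$. By Kesten's criterion and Fell's absorption principle, there are $g_1,\dots,g_r\in\Lambda$ with $\|\sum_s\lambda_{g_s}\otimes\bar\lambda_{g_s}\|=\|\sum_s\lambda_{g_s}\|<r$. ∎

*Proof of 0.1.1° and 0.2.1°.* Suppose that $M=P\overline\otimes Q$, with $P,Q$ of type II₁. As $M$ has no non-trivial central sequences, neither $P$ nor $Q$ is amenable. By 1.1, the identity map $M\to P\overline\otimes Q$ satisfies the assumptions of 0.3. So there are normal states $\mu_j$ on $P\overline\otimes\bar P$ with $\mu_j(v\otimes\bar v)\to1$ for all $v\in\mathcal U(P)$. Then $\|\sum_{s=1}^rv_s\otimes\bar v_s\|=r$ for all unitaries $v_s\in P$. By 1.1, $P$ is amenable, a contradiction. ∎

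*Proof of 0.1.2°.* Let $M=L(\Gamma)=B\rtimes_\sigma\Lambda$, with $\Lambda$ infinite. If $\Lambda$ were amenable, finitely supported positive definite functions $\varphi_k\to1$ would give ucp maps $bv_g\mapsto\varphi_k(g)bv_g$. These converge to the identity pointwise but not uniformly, contrary to property (T). So 5.1 applies.

Let $\eta_j\in L^2(B\overline\otimes\bar B)$ be the positive square roots of the states $\mu_j$ in 1.8, and put $\tilde\sigma_g=\sigma_g\otimes\bar\sigma_g$. We make $\mathcal H=L^2(B\overline\otimes\bar B)\otimes\ell^2\Lambda$ into an $M$-bimodule by
$$bv_g\cdot(\eta\otimes\delta_h)=(b\otimes1)\tilde\sigma_g(\eta)\otimes\delta_{gh},$$
$$(\eta\otimes\delta_h)\cdot bv_g=\big(1\otimes\overline{\sigma_h(b)^*}\big)\eta\otimes\delta_{hg}.$$
The two actions commute. Both are normal, being regular covariant representations.

The vectors $\xi_j=\eta_j\otimes\delta_e$ induce the trace on both sides. They asymptotically commute with $\mathcal U(B)$, because $\mu_j(v\otimes\bar v)\to1$. They asymptotically commute with the $v_g$, by the Powers–Størmer inequality. So they are asymptotically $M$-central, and by property (T), $\mathcal H$ has a non-zero central vector.

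As a $B$-bimodule, $\mathcal H$ is a multiple of the coarse bimodule. Hence some non-zero Hilbert–Schmidt operator on $L^2B$ commutes with $B$, and $B$ has a minimal projection. Since $M$ is a factor, $\Lambda$ acts ergodically on the center of $B$, preserving the trace. It follows that $B$ is finite dimensional. ∎

*Proof of 0.2.2°.* The group $\Lambda$ is non-amenable, because $M$ is non-amenable. By 5.1, the action $\Lambda\curvearrowright Y$ is weakly compact. So $L^\infty(Y)$ and $L^\infty(X)$ are both weakly compact Cartan subalgebras of $M$, and they are unitarily conjugate by (1.8.1). The two actions are therefore orbit equivalent, and (1.8.2) shows that they are virtually conjugate. ∎

**5.2. Remarks and open problems.** 1° The bound $n\geq11$ enters only through Theorem 0.4. Sections 4 and 5 apply without change to any $n\geq3$ for which that theorem holds. Our construction of flows needs each elementary matrix to be central in a Kazhdan subgroup, which fails for $n=3,4$.

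2° We do not prove that $L(\Gamma)$ has no Cartan subalgebra at all. The argument needs an embedding into a tensor product which confines the subalgebra to one leg. A crossed product provides one, while a general equivalence relation does not seem to.

3° Profiniteness is used in 4.2, to lift $L^\infty(X)$ equivariantly. It would be interesting to know whether 0.2.2° holds for other actions, notably for $SL(n,\mathbb Z)\curvearrowright\mathbb T^n$ with $n$ odd.

## References

[ALT] V. Alekseev, J. Liu, A. Thom: *Spectral gap, internality of relative commutants, and non-hyperlinear groups*, arXiv:2609.37761.

[AT] V. Alekseev, A. Thom: *Centralizers of sofic approximations of Kazhdan groups*, arXiv:2608.05362.

[BC] O. Becker, M. Chapman: *Stability of approximate group actions: uniform and probabilistic*, J. Eur. Math. Soc. **25** (2023).

[BL] O. Becker, A. Lubotzky: *Group stability and property (T)*, J. Funct. Anal. **278** (2020), 108298.

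[Be] B. Bekka: *Operator-algebraic superrigidity for $SL_n(\mathbb Z)$, $n\geq3$*, Invent. Math. **169** (2007), 401–425.

[BHV] B. Bekka, P. de la Harpe, A. Valette: "Kazhdan's property (T)", Cambridge University Press, 2008.

[BIP] R. Boutonnet, A. Ioana, J. Peterson: *Properly proximal groups and their von Neumann algebras*, Ann. Sci. Éc. Norm. Supér. **54** (2021).

[BOT] M. Burger, N. Ozawa, A. Thom: *On Ulam stability*, Israel J. Math. **193** (2013).

[C] A. Connes: *Classification of injective factors*, Ann. of Math. **104** (1976), 73–115.

[CJ] A. Connes, V. F. R. Jones: *Property T for von Neumann algebras*, Bull. London Math. Soc. **17** (1985).

[DOT] M. De Chiffre, N. Ozawa, A. Thom: *Operator algebraic approach to inverse and stability theorems for amenable groups*, Mathematika **65** (2019).

[DV] A. Dogon, I. Vigdorovich: *Hyperlinearity, stability and asymptotic spectral gap of higher rank lattices*, preprint, 2025.

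[DHI] D. Drimbe, D. Hoff, A. Ioana: *Prime II₁ factors arising from irreducible lattices in products of rank one simple Lie groups*, J. reine angew. Math. **757** (2019).

[FIT] A. Fernández Quero, A. Ioana, H. Tan: *A class of II₁ factors without non-trivial crossed product decompositions*, arXiv:2606.31929.

[G] L. Ge: *Applications of free entropy to finite von Neumann algebras, II*, Ann. of Math. **147** (1998).

[GH] W. T. Gowers, O. Hatami: *Inverse and stability theorems for approximate representations of finite groups*, Sb. Math. **208** (2017), 1784–1817.

[H] U. Haagerup: *Injectivity and decomposition of completely bounded maps*, Lect. Notes in Math. **1132** (1985).

[I] A. Ioana: *Cocycle superrigidity for profinite actions of property (T) groups*, Duke Math. J. **157** (2011).

[KP] M. Kalantar, N. Panagopoulos: *On invariant subalgebras of group C\* and von Neumann algebras*, Ergodic Theory Dynam. Systems **43** (2023).

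[vdK] W. van der Kallen: *Another presentation for Steinberg groups*, Indag. Math. **39** (1977).

[K] G. Kun: *On sofic approximations of property (T) groups*, arXiv:1606.04471.

[KT] G. Kun, A. Thom: *Inapproximability of actions and Kazhdan's property (T)*, arXiv:1901.03963.

[Mi] J. Milnor: "Introduction to algebraic K-theory", Princeton University Press, 1971.

[OA] OpenAI: preprint on finite index bimodules of lattice von Neumann algebras, github.com/openai/math, 2026 (described here from recollection of its announcement).

[OP] N. Ozawa, S. Popa: *On a class of II₁ factors with at most one Cartan subalgebra*, Ann. of Math. **172** (2010).

[P] S. Popa: *Independence properties in subalgebras of ultraproduct II₁ factors*, J. Funct. Anal. **266** (2014); arXiv:1308.3982.

[PV1] S. Popa, S. Vaes: *Group measure space decomposition of II₁ factors and W\*-superrigidity*, Invent. Math. **182** (2010).

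[PV2] S. Popa, S. Vaes: *Unique Cartan decomposition for II₁ factors arising from arbitrary actions of hyperbolic groups*, J. reine angew. Math. **694** (2014).

[V] D. Voiculescu: *The analogues of entropy and of Fisher's information measure in free probability theory, III: the absence of Cartan subalgebras*, Geom. Funct. Anal. **6** (1996).
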